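\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Crit}{Crit}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\newtheorem{mainth}{Theorem}
\newtheorem*{maincoro}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Counting non-repelling cycles]{Counting the non-repelling cycles of an endomorphism of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every holomorphic endomorphism $f$ of $\bP^k$ of degree $d\ge 2$, we show
that all but $d^{(k-1)n+o(n)}$ of the fixed points of $f^n$ are repelling and
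lie in the small Julia set. More generally, at most $\Lambda^2d^{(k-1)n+o(n)}$
of them have a multiplier of modulus at most $\Lambda$, uniformly in
$\Lambda\ge1$. The exponents of $d^n$ and of $\Lambda$ are both optimal.
Above the threshold $(k-1)\log d$, we also bound the growth rate of any family
of cycles by the entropy of its limit measures.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine how fast the number of
non-repelling cycles of a holomorphic endomorphism of $\bP^k$, and that of
cycles outside its small Julia set, can grow with the period. By a theorem of
Fatou, a rational function of degree $d\ge2$ has finitely many such cycles, and
Shishikura \cite{Sh87} found the optimal bound $2d-2$. There is no finiteness in
higher dimension. An endomorphism of $\bP^2$ may have infinitely many saddle
cycles, infinitely many attracting cycles \cite{Bu97,Ga98}, or infinitely many
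repelling cycles outside the small Julia set \cite{HP94,FS01}. We obtain here
the optimal exponential rate in every dimension, with no assumption on the map.

We first fix the notation. Throughout, $k\ge2$ and $d\ge 2$, and $f$ is a
holomorphic endomorphism of $\bP^k=\bP^k(\bC)$ of algebraic degree $d$. Let
$\omega$ be the Fubini--Study form, with $\int\omega^k=1$. The Green current
of $f$ is
\[
 T=\lim_{n\to\infty}d^{-n}(f^n)^*\omega=\omega+dd^cG,
\]
where $G$ is continuous, and it satisfies $f^*T=dT$. The measure $\mu:=T^k$ is
the unique measure of maximal entropy $k\log d$ \cite{BD01}. Its support $J$ is
the \emph{small Julia set}, and $f^{-1}(J)=J=f(J)$. We refer to \cite{DS10} for
these facts.

The set $\Fix(f^n)$ of fixed points of $f^n$ has
\[
 N_n:=1+d^n+\dots+d^{kn}
\]
elements, counted with multiplicity. The \emph{multipliers} of $p\in\Fix(f^n)$
are the eigenvalues of $D(f^n)_p$. For $\Lambda\ge1$, set
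\[
 R_n(\Lambda):=\bigl\{p\in\Fix(f^n)\cap J:\text{ every multiplier of $p$ has
 modulus}>\Lambda\bigr\}.
\]
The points of $R_n(\Lambda)$ are simple, so $N_n-\#R_n(\Lambda)$ is the number
of all the other fixed points of $f^n$, counted with multiplicity. For
$\Lambda=1$, these are the points that are non-repelling or lie outside $J$.

\subsection{Non-repelling cycles and small multipliers}
Briend--Duval \cite{BD99} proved that $N_n-\#R_n(1)=o(d^{kn})$. The best
estimate known to us is due to De Th\'elin--Dinh--Kaufmann \cite{DDK}. Their
exponential equidistribution theorem gives $N_n-\#R_n(1)=O(\xi^nd^{kn})$ for
some non-explicit $\xi=\xi(f)<1$, and also shows that most periodic points have
large multipliers. See \cite{GV,Yap} for related quantitative equidistribution
theorems. Our main result is the following.

\begin{mainth}\label{th:count}
There is a constant $C>0$, which can be chosen locally uniformly in $f$, such
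that for every $n\ge1$ and every $\Lambda\ge1$,
\begin{equation}\label{eq:main}
 N_n-\#R_n(\Lambda)\le\Lambda^2\,d^{(k-1)n}\exp\bigl(Cn^{2/3}\bigr).
\end{equation}
\end{mainth}

Thus every $\xi>1/d$ works, for every $f$. More generally, for $0\le\gamma<1$,
the proportion of fixed points of $f^n$ having a multiplier of modulus at most
$d^{\gamma n/2}$ is at most $d^{-(1-\gamma)n+o(n)}$. The bound \eqref{eq:main}
may be seen as a counterpart, for cycles, of De Th\'elin's inequality between
entropy and Lyapunov exponents \cite{dT08}.

Only $O(d^{kn/2})$ fixed points of $f^n$ have exact period less than $n$, and
$k/2\le k-1$. So Theorem \ref{th:count} yields a prime orbit theorem.

\begin{maincoro}
The number of repelling cycles of $f$ of exact period $n$ contained in $J$ is
\[
 \frac{d^{kn}}{n}+O\Bigl(d^{(k-1)n}\exp\bigl(Cn^{2/3}\bigr)\Bigr)
 \quad\text{as }n\to\infty.
\]
\end{maincoro}

As in \cite{BD99,DDK}, we obtain repelling points from contracting inverse
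branches, but we do not use the mixing of $\mu$. For a cycle to be repelling,
it suffices that a small ball around \emph{one} of its points can be pulled
back univalently, and with contraction, along the whole cycle. When this fails
at \emph{all} its points, we cut the cycle into a few long pieces, each
following the orbit of a point on a fixed hypersurface. Such itineraries grow
only like $d^{(k-1)n}$. Many periodic points could share an itinerary, however.
For this reason we count the fixed points of a small random perturbation of
$f^n$, and then follow them back to fixed points of $f^n$.

\subsection{Optimality of the exponents}
A polynomial endomorphism of $\bC^k$ is \emph{regular} if it extends
holomorphically to $\bP^k$. Our second result shows that neither exponent in
\eqref{eq:main} can be lowered. It also shows that, for large $d$, the repelling
points outside $J$ alone can nearly attain the rate $(k-1)\log d$.

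\begin{mainth}\label{th:sharp}
Fix $k\ge2$ and $d\ge2$.

$($i$)$ If $f$ is close enough to a given regular polynomial endomorphism of
degree $d$, then for every $n\ge 1$, at least $d^{(k-1)n}$ fixed points of
$f^n$, counted with multiplicity, are non-repelling and lie outside $J$.

$($ii$)$ There is $f$ of degree $d$ such that for every $n\ge1$, at least
$(d-1)^n(d^n-1)^{k-2}$ fixed points of $f^n$ are repelling and lie outside $J$.

$($iii$)$ Pick an integer $2\le m\le d$ and $\beta>0$, and set
$\Lambda_n:=(e^\beta\sqrt m)^n$. There is $f$ of degree $d$ such that, for
infinitely many $n$,
\[
 N_n-\#R_n(\Lambda_n)\ge e^{-3\beta n}\Lambda_n^2\,d^{(k-1)n}.
\]
\end{mainth}

Part (ii) develops the idea of perturbing a H\'enon map, used in
\cite{HP94,FS01}. Our method does not decide whether the factor
$\exp(Cn^{2/3})$ in \eqref{eq:main} can be replaced by a power of $n$, nor
whether $C$ can be chosen to depend only on $k$ and $d$.

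\subsection{Entropy of large families of cycles}
Since $f$ need not be expansive, it is not clear a priori that a large family
of cycles carries any entropy. A related lack of upper bounds for weighted sums
over periodic points is pointed out by Bianchi--Dinh \cite[Section 4]{BiD23}.
The proof of Theorem \ref{th:count} also gives the following.

\begin{mainth}\label{th:entropy}
Let $h>(k-1)\log d$. For $n$ in an infinite set of positive integers, let
$\Sigma_n\subset\Fix(f^n)$ be a union of cycles with
$\#\Sigma_n\ge e^{hn+o(n)}$, and let $\nu_n$ be the uniform probability measure
on $\Sigma_n$. Then every weak limit point of $(\nu_n)$ has entropy at least
$h$. In particular, if $\#\Sigma_n\ge d^{kn+o(n)}$, then $\nu_n\to\mu$.
\end{mainth}

\subsection{Organization of the article}
Section \ref{sec:key} contains four lemmas. The key one bounds the mean number
of fixed points of a perturbation of $f^n$ in a Bowen ball. Theorems
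\ref{th:count}, \ref{th:sharp} and \ref{th:entropy} are proved in Sections
\ref{sec:count}, \ref{sec:sharp} and \ref{sec:entropy}, respectively.

\section{Key lemmas}\label{sec:key}

We normalize the Fubini--Study metric so that, in each of the $k+1$ standard
affine charts, it is bounded above by the Euclidean metric. We write $\dist$
for the associated distance. For each $x\in\bP^k$, choose a standard chart
$z_x$ in which all coordinates of $x$ have modulus at most $1$. For $0<t\le1$,
let $B(x,t)$ be the Euclidean ball of center $x$ and radius $t$ in this chart.
There is $\kappa=\kappa(k)\ge1$ such that, on $B(x,1)$, the Euclidean metric is
at most $\kappa$ times the Fubini--Study metric. Hence
\[
 \{\dist(x,\cdot)<t/\kappa\}\subset B(x,t)\subset\{\dist(x,\cdot)<t\}.
\]
Fix a Lipschitz constant $L\ge2$ of $f$. The letters $C$ and $c$ denote positive
constants, possibly changing from line to line, that depend only on $k,d,L$ and
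an upper bound for $\sup|G|$. The same goes for the threshold implicit in
``$n$ large''. All of these can be chosen locally uniformly in $f$.

The Bowen distances and the Bowen balls are
\[
 \dist_\ell(x,y):=\max_{0\le j<\ell}\dist\bigl(f^j(x),f^j(y)\bigr)
 \quad\text{and}\quad U_\ell(x,t):=\{\dist_\ell(x,\cdot)<t\}.
\]
We also set $U_\ell(Y,t):=\bigcup_{y\in Y}U_\ell(y,t)$ for $Y\subset\bP^k$, and
$K_t:=\{\dist(\cdot,J)\ge t\}$.

The first lemma is an effective form of entropy estimates due to Gromov
\cite{Gr03} in case (i), and to De Th\'elin \cite{dT06} and Dinh \cite{Di07} in
case (ii).

\begin{lemma}\label{lem:cover}
Let $\ell\ge1$ and $0<t\le1$.

$($i$)$ A hypersurface $Y$ of $\bP^k$ is covered by at most
$C(\deg Y)\,t^{-2k}d^{(k-1)\ell}$ balls $U_\ell(\cdot,t)$.

$($ii$)$ The set $K_t$ is covered by at most $C\ell\,t^{-2k-2}d^{(k-1)\ell}$
balls $U_\ell(\cdot,t)$.
\end{lemma}

\begin{proof}
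The form $\Omega:=\sum_{j<\ell}(f^j)^*\omega$ is cohomologous to $a\omega$,
where $a:=\sum_{j<\ell}d^j\le d^\ell$. If $Y\subset\bP^k$ is an analytic set of
pure dimension $q\ge1$ and $y\in Y$, then
\begin{equation}\label{eq:lelong}
 \int_{Y\cap U_\ell(y,t/2)}\Omega^q\ge c\,t^{2q}.
\end{equation}
Indeed, embed $Y$ in $(\bP^k)^\ell$ by $(\mathrm{id},f,\dots,f^{\ell-1})$. The
product of the balls $B(f^j(y),t/2)$ contains the Euclidean ball of radius
$t/2$ centered at the image of $y$. On this product, the sum of the
Fubini--Study forms dominates $c$ times the Euclidean K\"ahler form. So
\eqref{eq:lelong} follows from Lelong's inequality, whose constant does not
depend on the ambient dimension.

Pick a maximal $t$-separated subset, for $\dist_\ell$, of $Y$ in case (i) and of
$K_t$ in case (ii). The Bowen balls of radius $t$ around its points form a
cover, and those of radius $t/2$ are disjoint. Since
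$\int_Y\Omega^{k-1}=a^{k-1}\deg Y$, we obtain (i) from \eqref{eq:lelong}.

In case (ii), the disjoint balls lie in $K_{t/2}$. Pick a smooth $\chi\ge0$
that equals $1$ on $K_{t/2}$, vanishes near $J$, and satisfies
$\pm dd^c\chi\le Ct^{-2}\omega$. We have $\Omega=aT-dd^c\psi$, where
$\psi:=\sum_{j<\ell}G\circ f^j$, so that $|\psi|\le C\ell$. Since $\chi T^k=0$,
\[
 \int\chi\,\Omega^k
 =-\sum_{q=0}^{k-1}\int\psi\,dd^c\chi\wedge\Omega^q\wedge(aT)^{k-1-q}
 \le C\ell\,t^{-2}a^{k-1}.
\]
Now (ii) follows from \eqref{eq:lelong} for $Y=\bP^k$.
\end{proof}

We will control the size of an inverse branch by making it avoid a grid of
hyperplanes.

\begin{lemma}\label{lem:grid}
There is $C_1=C_1(k)\ge1$ with the following property. For every $0<\tau\le1$,
there is a hypersurface $H_\tau$ of degree at most $C_1\tau^{-2}$ such that
every holomorphic map $g$ from a Euclidean ball of radius $s$ in $\bC^k$ to
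$\bP^k\setminus H_\tau$ satisfies $\|Dg\|\le C_1\tau/s$ at the center.
\end{lemma}

\begin{proof}
In homogeneous coordinates $[X_0:\dots:X_k]$, let $H_\tau$ be the union of the
hyperplanes $\{X_a=0\}$ and $\{X_a=wX_b\}$, where $a\ne b$,
$w\in\tau\bZ[\sqrt{-1}]$ and $|w|\le3$. Let $0$ be the center of the ball. Each
coordinate $g_a$ of $g$ in the chart $z_{g(0)}$ is holomorphic, and
$|g_a(0)|\le1$. Pick $w\in\tau\bZ[\sqrt{-1}]$ with $|g_a(0)-w|\le\tau$. The
function $(g_a-w)/\tau$ omits $0$ and $1$ and has modulus at most $1$ at the
center. By Schottky's theorem, it is bounded by an absolute constant on the
ball of radius $s/2$. Cauchy's inequality completes the proof.
\end{proof}

The next lemma plays the role of Yomdin's bound on local volume growth
\cite{Yo87}; see \cite{BN19} for a quantitative form of that bound for analytic
maps. We give a direct proof by gluing plurisubharmonic (psh) functions. Set
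$\rho:=1/(2\kappa L)$ and $t_0:=(\rho/(2\kappa))^2$.

\begin{lemma}\label{lem:mass}
Let $x\in\bP^k$, $n\ge2$, $0<t\le t_0$ and $b>0$. Let $\Phi$ be a continuous psh
function on $B(x,\rho)\times B(f^{n-1}(x),\rho)$ with $0\le\Phi\le b$, and set
$v(y):=\Phi(y,f^{n-1}(y))$. Then
\[
 \int_{U_n(x,t)}(dd^cv)^k\le C\,b^k\exp\Bigl(\frac{Cn}{|\log t|}\Bigr).
\]
\end{lemma}

\begin{proof}
Set $x_j:=f^j(x)$ and $R:=\rho/(2\kappa t)$, so that $R\ge t^{-1/2}\ge2$. Near
$x_j$, use the coordinates $\zeta=(z_{x_j}-z_{x_j}(x_j))/(\kappa t)$. Then
$B(x_j,\rho)=\{|\zeta|<2R\}$, and on this ball $f$ is given by a holomorphic
map $f_j$ with $|f_j(\zeta)|\le\kappa L|\zeta|$. If $y\in U_n(x,t)$, then
$f^j(y)\in\{|\zeta|<1\}$ for every $0\le j<n$. Set
\[
 \theta:=1+\frac{\log(2\kappa L)}{\log R}\quad\text{and}\quad
 a_j:=\frac{2b\,\theta^{n-1-j}}{\log R}.
\]
By descending induction on $j=n-1,\dots,0$, we construct continuous psh
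functions $\Phi_j$ on $\{|\xi|<2R\}\times\bC^k$ such that
\begin{equation}\label{eq:growth}
 0\le\Phi_j(\xi,\zeta)\le a_j\log\max\{|\zeta|,R\}.
\end{equation}
Put $\Psi_{n-1}:=\Phi$, and $\Psi_j(\xi,\zeta):=\Phi_{j+1}(\xi,f_j(\zeta))$ for
$j<n-1$. Define
\[
 \Phi_j(\xi,\zeta):=
 \begin{cases}
  \max\{\Psi_j(\xi,\zeta),\,a_j\log|\zeta|\}&\text{if }|\zeta|\le R,\\
  a_j\log|\zeta|&\text{if }|\zeta|>R.
 \end{cases}
\]
On $\{|\zeta|\le R\}$, we have $\Psi_{n-1}\le b<a_{n-1}\log R$. For $j<n-1$,
the induction hypothesis gives there
\[
 \Psi_j\le a_{j+1}\log(\kappa LR)<a_{j+1}\log(2\kappa LR)=a_j\log R.
\]
So $\Phi_j=a_j\log|\zeta|$ near $\{|\zeta|=R\}$. Hence $\Phi_j$ is continuous
and psh, and satisfies \eqref{eq:growth}.

Since $\Psi_j\ge0$, we have $\Phi_j=\Psi_j$ on $\{|\zeta|\le1\}$. Therefore the
psh function $u(\xi):=\Phi_0(\xi,\xi)$ coincides with $v$ on the open set
$U_n(x,t)\subset\{|\xi|<1\}$. On $\{|\xi|<2\}$, we have $0\le u\le2b\theta^n$.
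The Chern--Levine--Nirenberg inequality now gives
$\int_{\{|\xi|<1\}}(dd^cu)^k\le Cb^k\theta^{kn}$, and
$\theta\le1+C/|\log t|$.
\end{proof}

We now introduce the perturbations. For $n$ large, set
\[
 \eta:=L^{-5n},\qquad\delta:=L^{-4n},\qquad
 \cA:=\{x\in\bP^k:\dist(f^n(x),x)\le\delta\}.
\]
Let $\cE$ be the set of complex matrices $E=(E_{ab})_{0\le a,b\le k}$ with all
$|E_{ab}|<\eta$, equipped with the normalized Lebesgue measure $dE$. Let $A_E$
be the automorphism of $\bP^k$ induced by $I+E$. Both $A_E$ and $A_E^{-1}$ move
every point by at most $C\eta\le\delta$. In particular,
\[
 P_E:=\Fix(A_E^{-1}\circ f^n)\subset\cA.
\]

\begin{lemma}\label{lem:mean}
Let $n$ be large. For almost every $E\in\cE$, the set $P_E$ consists of $N_n$
distinct points. Moreover, for every $x\in\cA$ and every $0<t\le t_0$,
\[
 \int_{\cE}\#\bigl(P_E\cap U_n(x,t)\bigr)\,dE
 \le Cn^k\exp\Bigl(\frac{Cn}{|\log t|}\Bigr).
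\]
\end{lemma}

\begin{proof}
We may assume that $z_x$ is the chart $\{X_0=1\}$. Let $y\in B(x,\rho)$ and
$y'\in B(f^{n-1}(x),\rho)$. Then $\dist(f(y'),x)\le L\rho+\delta<1/\kappa$, so
$f(y')\in B(x,1)$. With $z:=z_x(y)$ and $w:=z_x(f(y'))$, the equation
$f(y')=A_E(y)$ reads
\[
 E_{a0}=h_a(y,y'):=w_a\Bigl(1+E_{00}+\sum_{b=1}^kE_{0b}z_b\Bigr)
 -z_a-\sum_{b=1}^kE_{ab}z_b,\qquad 1\le a\le k.
\]
The map $h=(h_1,\dots,h_k)$ is holomorphic, is bounded by $C$, and does not
involve $e:=(E_{10},\dots,E_{k0})$. Fix all the other entries of $E$. Set
$U:=U_n(x,t)$ and $\tilde h(y):=h(y,f^{n-1}(y))$ on $U$, so that
$P_E\cap U=\tilde h^{-1}(e)$.

The normalized Lebesgue measure on the polydisk of radius $\eta$ is bounded by
$C\bigl(dd^c\log(1+|e|^2/\eta^2)\bigr)^k$. By the change of variables formula,
the mean of $\#\tilde h^{-1}(e)$ over $e$ is therefore at most
\[
 C\int_U\bigl(dd^c\log(1+|\tilde h|^2/\eta^2)\bigr)^k.
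\]
Lemma \ref{lem:mass} applies to $\Phi=\log(1+|h|^2/\eta^2)$ with $b=Cn$.
Integrating over the remaining entries of $E$ gives the stated estimate.

By Sard's theorem, almost every $e$ is a regular value of $\tilde h$. The map
$\tilde h-e$ is the product of $z_x\circ f^n-z_x\circ A_E$ and a nowhere
vanishing function. So for almost every $E$, all the fixed points of
$A_E^{-1}\circ f^n$ in $U$ are simple. Finitely many such balls $U$ cover $\cA$,
and $A_E^{-1}\circ f^n$ is an endomorphism of degree $d^n$. This proves the
first assertion.
\end{proof}

\section{Proof of Theorem \ref{th:count}}\label{sec:count}

After increasing $C$, it is enough to treat large $n$. Pick $\Lambda\ge1$; no
constant or threshold below depends on it. Set
\[
 \eps:=\exp(-n^{1/3}),\quad M:=\lceil n^{2/3}\rceil,\quad
 r:=\frac{\eps}{2L^M},\quad\tau:=\frac{\eps}{2C_1n},\quad
 \sigma:=\frac{r}{8\kappa C_1\Lambda}.
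\]
Let $\Crit(f)$ be the critical set of $f$, and consider the hypersurface
\[
 Z:=f\bigl(\Crit(f)\cup H_\tau\bigr).
\]
Then $\deg Z\le\exp(Cn^{1/3})$ and $\deg H_\sigma\le\Lambda^2\exp(Cn^{2/3})$.

Set $W_1:=K_{r/(2\kappa)}$ and $W_2:=U_n(H_\sigma,\eps)$. Let $W_3$ be the set
of points $y$ for which there are integers $0=n_0<n_1<\dots<n_m=n$, with
$m\le n/M+1$, such that
\[
 f^{n_a}(y)\in U_{n_{a+1}-n_a}(Z,\eps)\quad\text{for every }0\le a<m.
\]
Writing $x_j:=f^j(x)$ from now on, we define the exceptional set
\[
 \cB:=\{x\in\cA:x_i\in W_1\cup W_2\cup W_3\text{ for some }0\le i\le2n\}.
\]
It does not depend on $E$. We first show that it is small.

\begin{claim}\label{cl:small}
We have $\displaystyle\int_{\cE}\#(P_E\cap\cB)\,dE\le\Lambda^2d^{(k-1)n}\exp(Cn^{2/3})$.
\end{claim}

\begin{proof}
Each of $W_1,W_2,W_3$ is covered by at most
$\Lambda^2d^{(k-1)n}\exp(Cn^{2/3})$ sets of $\dist_n$-diameter at most $4\eps$.
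For $W_1$ and $W_2$, this follows from parts (ii) and (i) of Lemma
\ref{lem:cover}, respectively. For $W_3$, there are at most $n^{n^{1/3}+1}$
choices of $(n_a)$. Given one, apply Lemma \ref{lem:cover}(i) to $Z$ with each
of the lengths $n_{a+1}-n_a$, and prescribe for each $a$ the Bowen ball of
radius $2\eps$ containing $f^{n_a}(y)$. The number of sets so obtained is at
most
\[
 \prod_{a<m}\Bigl(C(\deg Z)\,\eps^{-2k}d^{(k-1)(n_{a+1}-n_a)}\Bigr)
 \le\exp(Cmn^{1/3})\,d^{(k-1)n},
\]
and $m\le n^{1/3}+1$.

Let $S$ be one of these covering sets, and let $0\le i\le2n$. For $x\in\cA$, we
have $\dist(x_{j+n},x_j)\le L^j\delta$ for every $j\ge0$. Each $0\le j<n$ is
congruent modulo $n$ to some $j'\in[i,i+n)$, and then
$\dist(x_{j'},x_j)\le2L^{2n}\delta\le\eps/2$. So $\{x\in\cA:x_i\in S\}$ has
$\dist_n$-diameter at most $5\eps$.

Consequently, $\cB$ is covered by at most $\Lambda^2d^{(k-1)n}\exp(Cn^{2/3})$
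balls $U_n(x,6\eps)$ with $x\in\cA$. We conclude by Lemma \ref{lem:mean} with
$t=6\eps$.
\end{proof}

Outside $\cB$, we can find an inverse branch of $f^n$ on a ball of radius $r$.

\begin{claim}\label{cl:branch}
For every $x\in\cA\setminus\cB$, there are an integer $j\in[n,2n]$ and a
holomorphic map $g:B(x_j,r)\to\bP^k\setminus H_\sigma$ such that
\[
 f^n\circ g=\mathrm{id},\qquad g(x_j)=x_{j-n},\qquad
 B(x_j,r/2)\cap J\ne\emptyset.
\]
\end{claim}

\begin{proof}
Fix $j\in[n,2n]$, and set $B^\ell:=B(x_j,(2-\ell/n)r)$ for $0\le\ell\le n$.
Starting from $g_0:=\mathrm{id}$, we try to construct holomorphic maps
$g_\ell:B^\ell\to\bP^k$ such that
\begin{equation}\label{eq:branch}
 f\circ g_{\ell}=g_{\ell-1}\ \ (\ell\ge1),\qquad g_\ell(x_j)=x_{j-\ell},\qquad
 \dist(g_\ell,x_{j-\ell})<\eps\ \text{ on }B^\ell.
\end{equation}
Suppose that $g_\ell$ has been constructed, with $\ell<n$. If $g_\ell(B^\ell)$
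meets $Z$, we stop and say that $j$ is \emph{blocked}. Otherwise, since $f$ is
an unbranched covering over $\bP^k\setminus Z$, the map $g_\ell$ lifts to
\[
 g_{\ell+1}:B^\ell\to\bP^k\setminus f^{-1}(Z)\subset\bP^k\setminus H_\tau
 \quad\text{with }g_{\ell+1}(x_j)=x_{j-\ell-1}.
\]
By Lemma \ref{lem:grid}, $\|Dg_{\ell+1}\|\le C_1\tau n/r=\eps/(2r)$ on
$B^{\ell+1}$. So \eqref{eq:branch} holds for $\ell+1$.

Suppose that $j$ is blocked at step $\ell$, and pick $b\in B^\ell$ with
$y:=g_\ell(b)\in Z$. For $0\le i\le\ell$, the point $f^i(y)=g_{\ell-i}(b)$ is at
distance less than $\eps$ from $x_{j-\ell+i}$. For $0\le i\le M$, the point
$f^{\ell+i}(y)=f^i(b)$ is at distance less than $2rL^i\le\eps$ from $x_{j+i}$.
Hence
\begin{equation}\label{eq:blocked}
 x_{j-\ell}\in U_{\ell+M}(Z,\eps).
\end{equation}

Assume now that every $j\in[n,2n]$ is blocked. Set $i_0:=2n+M$. As long as
$i_a\ge n+M$, apply \eqref{eq:blocked} to $j=i_a-M\in[n,2n]$ and set
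$i_{a+1}:=j-\ell$. Then
\[
 1\le i_{a+1}\le i_a-M\quad\text{and}\quad
 x_{i_{a+1}}\in U_{i_a-i_{a+1}}(Z,\eps).
\]
The process ends at some $i_q<n+M$, so that $i_0-i_q>n$. The intervals
$[i_{a+1},i_a)$ have length at least $M$ and partition $[i_q,i_0)$. At most
$n/M+1$ of them meet $[i_q,i_q+n)$. Truncating the rightmost of these at
$i_q+n$, we see that $x_{i_q}\in W_3$. Since $i_q\le2n$, this contradicts
$x\notin\cB$.

So some $j\in[n,2n]$ is not blocked, and we set $g:=g_n$ on $B^n=B(x_j,r)$. If
the image of $g$ met $H_\sigma$, then \eqref{eq:branch} would give
$x_{j-n}\in W_2$, which is excluded. Finally, $x_j\notin W_1$ means that
$\dist(x_j,J)<r/(2\kappa)$, so $B(x_j,r/2)$ meets $J$.
\end{proof}

This inverse branch allows us to remove the perturbation.

\begin{claim}\label{cl:continue}
For every $E\in\cE$, there is an injective map
$\pi_E:P_E\setminus\cB\to R_n(\Lambda)$ such that $\dist_n(x,\pi_E(x))<\eps$
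for every $x\in P_E\setminus\cB$.
\end{claim}

\begin{proof}
Pick $x\in P_E\setminus\cB$. Let $j$ and $g$ be given by Claim \ref{cl:branch},
and set $i:=j-n\in[0,n]$. For $s\in[0,1]$, define
\[
 \alpha_s:=A_{sE}^{-1}\circ f^{n-i}\quad\text{and}\quad F_s:=f^i\circ\alpha_s.
\]
Then $F_0=f^n$, $\alpha_1(x_i)=x$, $F_1(x_i)=x_i$, and
$\dist(F_s,f^n)\le L^n\delta$ on $\bP^k$.

Identify $B(x_j,1)$ with the unit ball of $\bC^k$, with $x_j=0$. Let $D$ be the
closed ball of radius $r/2$, and set $\delta':=\kappa L^n\delta$. For $n$ large,
$\delta'\le r/16$. Since $\dist(x_i,x_j)\le L^n\delta$, we have
$|g(0)|\le\delta'$. By Lemma \ref{lem:grid},
$\|Dg\|\le2C_1\sigma/r=1/(4\kappa\Lambda)$ on $D$, for the Fubini--Study metric
on the target. In particular $g(D)\subset B(x_j,1)$. The map
$e_s:=F_s\circ g-\mathrm{id}$ is holomorphic on $B(x_j,r)$, with
$|e_s|\le\delta'$. Using Cauchy's inequality for $e_s$, we obtain in Euclidean
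norms
\[
 \|Dg\|\le\frac1{4\Lambda}\quad\text{and}\quad\|De_s\|\le\frac18
 \quad\text{on }D.
\]
Thus $g-e_s$ is $(3/8)$-Lipschitz on $D$ and moves $0$ by at most
$2\delta'\le r/8$. It maps $D$ into itself and has a unique fixed point $z_s$
there. This point depends continuously on $s$, and $|z_s|\le4\delta'$. Since
$e_1(0)=F_1(x_i)=g(0)$, we have $z_1=0$.

Set $y_s:=g(z_s)$. Then $F_s(y_s)=z_s+e_s(z_s)=y_s$, and
\[
 \bigl\|(DF_s)_{y_s}^{-1}\bigr\|
 =\bigl\|(Dg)_{z_s}\bigl(I+(De_s)_{z_s}\bigr)^{-1}\bigr\|
 \le\frac{2}{7\Lambda}<\frac1\Lambda.
\]
The point $p_s:=\alpha_s(y_s)$ is fixed by
$\alpha_s\circ f^i=A_{sE}^{-1}\circ f^n$. The differential of this map at $p_s$
has the same eigenvalues as $(DF_s)_{y_s}$, and they all have modulus
$>\Lambda$. So $(p_s)$ is a continuous path of simple fixed points, with
$p_1=x$. We set $\pi_E(x):=p_0$.

Since $e_0=0$, the point $y_0=z_0$ is the limit of $g^m(b)$ as $m\to\infty$, for
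every $b\in D$. We can take $b\in J$. As $J$ is closed and totally invariant,
we get $y_0\in J$, and then $p_0=f^{n-i}(y_0)\in J$. Hence
$p_0\in R_n(\Lambda)$. Moreover $|y_0-x_i|=|g(z_0)-g(0)|\le\delta'$, so
$\dist(p_0,x)\le L^n\delta'+\delta$, and
\[
 \dist_n(p_0,x)\le L^{2n}\delta'+L^n\delta\le(\kappa+1)L^{-n}<\eps.
\]

Finally, let $(p_s)$ and $(p'_s)$ be the paths associated to $x$ and $x'$. The
set $\{s:p_s=p'_s\}$ is closed in $[0,1]$. It is also open, by the implicit
function theorem, because these fixed points are simple. So $p_0=p'_0$ implies
$x=x'$.
\end{proof}

By Lemma \ref{lem:mean} and Claim \ref{cl:continue}, for almost every
$E\in\cE$,
\[
 N_n-\#R_n(\Lambda)\le\#P_E-\#(P_E\setminus\cB)=\#(P_E\cap\cB).
\]
Integrating over $\cE$ and using Claim \ref{cl:small}, we obtain
\eqref{eq:main}. \qed

\section{Proof of Theorem \ref{th:sharp}}\label{sec:sharp}

We have $d^{-kn}(f^n)^*\nu\to\mu$ for every smooth probability measure $\nu$ on
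$\bP^k$ (see \cite{DS10}). Hence, for every $V\subset\bP^k$ with non-empty
interior,
\begin{equation}\label{eq:locate}
 f^{-1}(V)\subset V\quad\text{implies}\quad J\subset\overline V.
\end{equation}

\subsection*{Non-repelling cycles}
We prove (i). Let $f_0$ be a regular polynomial endomorphism of degree $d$, let
$\Pi$ be the hyperplane at infinity, and set $U:=\Pi\cup\{z\in\bC^k:|z|>R\}$.
For $R$ large, $f_0(\overline U)\subset U$. Since $\Pi$ is critical, we may also
assume that the Fubini--Study Jacobian of $f_0$ is less than $1$ on
$\overline U$. Both properties hold for every $f$ in a connected neighborhood
of $f_0$.

For such $f$, the map $f^n$ has no fixed point on $\partial U$. So the number
of its fixed points in $U$, counted with multiplicity, does not depend on $f$.
Restricting $f_0$ to $\Pi\cong\bP^{k-1}$, we see that this number is at least
$d^{(k-1)n}$. These points are not repelling, because $|\det D(f^n)|<1$ at each
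of them. They lie outside $J$ by \eqref{eq:locate} for $V=\bP^k\setminus U$.

\subsection*{Repelling cycles outside the small Julia set}
We prove (ii). For $a\ge2$, consider the maps of $\bC^2$
\[
 h_t(z,w):=\bigl(a(w^{d-1}-1)+tz^d,\ az+w^d\bigr),
\]
which are regular for $t\ne0$. When $d=2$, the limit $h_0$ is a H\'enon map. For
$a$ large, $h_0$ has $d-1$ inverse branches $(z',w')\mapsto(z,w)$ on the bidisk
of radius $3$, given by
\[
 w=\zeta\,(1+z'/a)^{1/(d-1)},\qquad z=(w'-w^d)/a,\qquad\zeta^{d-1}=1.
\]
They tend uniformly to the constants $(0,\zeta)$ as $a\to\infty$. Fix $a$ so
large that they are strict contractions of the closed bidisk $\Delta$ of radius
$2$, with disjoint images in its interior. These inverse branches persist for
$|t|\ll1$. Composing them, we find $(d-1)^n$ repelling fixed points of $h_t^n$
in $\Delta$.

Set $s:=8a^2$ and $R:=s^d/(2a)\ge s$, and let
$V:=\{(z,w):|z|\ge\max\{R,|w|\}\}$. We check that $h_t^{-1}(V)\subset V$ for
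$|t|\ll1$. Pick $(z,w)\notin V$, and set $(z',w'):=h_t(z,w)$.

{\bfseries (a)} If $|w|\ge s$, then $a|z|\le|w|^d/2$ and $|z|\le(R/s)|w|$. So
\[
 |z'|\le\bigl(2a/s+|t|(R/s)^d\bigr)|w|^d<|w|^d/2\le|w'|.
\]

{\bfseries (b)} If $|w|<s$, then $|z|<R$. So
$|z'|\le2as^{d-1}+|t|R^d=R/2+|t|R^d<R$.

In both cases $(z',w')\notin V$, as required. Now fix $0<|t|\ll1$ and set
\[
 f(z,w,z_3,\dots,z_k):=\bigl(h_t(z,w),z_3^d,\dots,z_k^d\bigr).
\]
By \eqref{eq:locate}, $J\cap\bC^k\subset V\times\bC^{k-2}$, and
$V\cap\Delta=\emptyset$. Take for $(z,w)$ one of the points found above and for
$z_3,\dots,z_k$ any $(d^n-1)$-th roots of unity. This gives
$(d-1)^n(d^n-1)^{k-2}$ repelling fixed points of $f^n$ outside $J$.

\subsection*{Cycles with a small multiplier}
We prove (iii). Let $\phi_0$ be the Latt\`es map of degree $m$ induced by the
multiplication by $\sqrt{-m}$ on $(\bC/\bZ[\sqrt{-m}])/\{\pm1\}\cong\bP^1$. Its
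Julia set is $\bP^1$. It multiplies by $\sqrt m$ a flat metric that is smooth
outside the finite postcritical set. Choose the coordinate so that $\infty$ is
postcritical, and pick a disk $B\Subset\bC$ whose closure avoids the
postcritical set.

All the $m^N$ inverse branches of $\phi_0^N$ are defined near $\overline B$, and
the diameters of their images of $B$ tend uniformly to $0$. By the
equidistribution of preimages (see \cite{DS10}), there is $c_0>0$ such that, for
$N$ large, at least $c_0m^N$ of them map $\overline B$ into $B$. Since the flat
and Euclidean metrics are comparable on $\overline B$, we may also assume that
their derivatives have modulus at least $2c_0m^{-N/2}$. Fix such an $N$ with
$c_0\ge e^{-\beta N}$.

Write $\phi_0=[P_0:Q_0]$, where $\infty=\{X_0=0\}$. Let $(P,Q)$ be a coprime
pair of binary forms of degree $d$ close to $(X_0^{d-m}P_0,X_0^{d-m}Q_0)$. Then
$\phi:=[P:Q]$ is as close as we wish to $\phi_0$ on any given compact subset of
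$\bC$. The orbits involved in the above inverse branches stay in such a compact
set. So $\phi^N$ has at least $c_0m^N$ inverse branches $\overline B\to B$ with
disjoint images and with derivatives of modulus at least $c_0m^{-N/2}$.
Composing them, for every multiple $n$ of $N$ we find at least $(e^{-\beta}m)^n$
fixed points of $\phi^n$ whose multiplier has modulus at most $\Lambda_n$.

Set $f:=[P(X_0,X_1):Q(X_0,X_1):X_2^d:\dots:X_k^d]$. Represent each of these
fixed points by a vector $v\in\bC^2\setminus\{0\}$ fixed by the $n$-th iterate
of $(P,Q)$. The $d^{(k-1)n}$ points $[v:z_2:\dots:z_k]$ with $z_a^{d^n}=z_a$ are
fixed by $f^n$. The projection to $[X_0:X_1]$ is a submersion at these points
and semiconjugates $f$ to $\phi$. So each of them has a multiplier of modulus
at most $\Lambda_n$. Since $(e^{-\beta}m)^n=e^{-3\beta n}\Lambda_n^2$, this
proves (iii). \qed

\section{Proof of Theorem \ref{th:entropy}}\label{sec:entropy}

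For a continuous function $\varphi$ on $\bP^k$, set
$\varphi_n:=\sum_{j<n}\varphi\circ f^j$. Let $m_\varphi$ be the modulus of
continuity of $\varphi$, and let $\mathcal P(\varphi)$ be its topological
pressure. We recall two results from ergodic theory. The entropy map
$\nu\mapsto h_\nu(f)$ of a $C^\infty$ self-map of a compact manifold is upper
semicontinuous \cite{Ne89}. Consequently, by \cite[Theorem 9.12]{Wa82}, every
invariant probability measure $\nu$ satisfies
\begin{equation}\label{eq:dual}
 h_\nu(f)=\inf_\varphi\Bigl(\mathcal P(\varphi)-\int\varphi\,d\nu\Bigr).
\end{equation}

Fix $\varphi$, and use the notation of Section \ref{sec:count} with
$\Lambda=1$. Set
\[
 I_n:=\int_{\cE}\sum_{x\in P_E}e^{\varphi_n(x)}\,dE.
\]
For $0<t\le t_0$, let $Q$ be a maximal $t$-separated subset of $\cA$ for
$\dist_n$. By Lemma \ref{lem:mean},
\[
 I_n\le Cn^k\exp\Bigl(\frac{Cn}{|\log t|}+n\,m_\varphi(t)\Bigr)
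 \sum_{q\in Q}e^{\varphi_n(q)}.
\]
Letting $n\to\infty$ and then $t\to0$, we obtain
$\limsup_{n\to\infty}\frac1n\log I_n\le\mathcal P(\varphi)$.

By Markov's inequality and Claim \ref{cl:small}, for each large $n$ we can pick
$E\in\cE$ such that
\[
 \#P_E=N_n,\qquad\#(P_E\cap\cB)\le3d^{(k-1)n}\exp(Cn^{2/3}),\qquad
 \sum_{x\in P_E}e^{\varphi_n(x)}\le3I_n.
\]
The image of $\pi_E$ then misses at most $3d^{(k-1)n}\exp(Cn^{2/3})$ points of
$\Fix(f^n)$. Let $\Sigma'_n$ be its intersection with $\Sigma_n$. Since
$h>(k-1)\log d$, we have $\#\Sigma'_n/\#\Sigma_n\to1$. As $\nu_n$ is invariant,
the mean of $\varphi_n/n$ over $\Sigma'_n$ is therefore
$\int\varphi\,d\nu_n+o(1)$. Jensen's inequality and Claim \ref{cl:continue}
give
\[
 h+\int\varphi\,d\nu_n+o(1)
 \le\frac1n\log\sum_{p\in\Sigma'_n}e^{\varphi_n(p)}
 \le m_\varphi(\eps)+\frac1n\log(3I_n).
\]
Here $\eps=\exp(-n^{1/3})\to0$. So every weak limit point $\nu$ of $(\nu_n)$
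satisfies $h+\int\varphi\,d\nu\le\mathcal P(\varphi)$. This holds for every
$\varphi$, and \eqref{eq:dual} yields $h_\nu(f)\ge h$. If $h=k\log d$, then
$\nu=\mu$ by the uniqueness of the measure of maximal entropy. \qed

\end{document}
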